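# Multipodality of entropy-maximizing graphons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graphon maximizing entropy at given edge and triangle densities is a step function. We prove the same in every phase of every model with finitely many subgraph density constraints, for every dense exponential random graph model, and for the upper and lower tail problems for subgraph densities in dense $G(n,p)$.

## 1. Introduction

A graphon is a symmetric measurable function $W:[0,1]^2\to[0,1]$. Its entropy is
$$S(W)=\tfrac12\iint s(W),\qquad s(w)=-w\log w-(1-w)\log(1-w).$$
It is *multipodal* if it is a.e. constant on each product of two parts of some finite partition of $[0,1]$.

Fix finite simple graphs $H_1,\dots,H_r$, let $t(W)=(t(H_i,W))_i$ be the vector of homomorphism densities, and put
$$B(\tau)=\max\{S(W):t(W)=\tau\}.$$
By the large deviation principle of Chatterjee and Varadhan [CV], the maximizers describe typical large graphs with densities near $\tau$.

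The conjecture that these maximizers are multipodal comes from simulations of Radin, Ren and Sadun [RRS]. Radin [Ra] lists as a basic open problem whether a non-multipodal maximizer can occur in a phase. DiCarlo and Sadun [DS] record that this is open even for edges and triangles.

### Previous results

- Kenyon, Radin, Ren and Sadun [K1] proved multipodality for edge and $k$-star constraints.
- For edges and triangles, it is known in certain regions near the Erdős–Rényi curve [K2, N1], near a segment of edge density $1/2$ [N2], and near the boundary of the feasible region [RS].
- For exponential random graphs and tail problems, the optimizers are known in the replica symmetric regimes [CD, LZ, Zh]. Lim, Im, Kim, Nam and Yang [L+] proved that upper tail optimizers for regular graphs have two blocks near the Lubetzky–Zhao phase boundary, away from one exceptional point.
- A preprint of Alvarado, Ramon and Wang [ARW] asserts that, for analytically independent constraints and almost every $\tau$, some maximizer is multipodal, and that all are under an additional isolation hypothesis. We do not use that work.

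### New results

**Theorem 1.** For every feasible pair of edge and triangle densities, every entropy maximizer is multipodal.

**Theorem 2.** For arbitrary $H_1,\dots,H_r$, every maximizer at $\tau$ is multipodal if
$$\limsup_{\tau'\to\tau}\frac{B(\tau')-B(\tau)}{|\tau'-\tau|}<\infty. \tag{1}$$
Condition (1) holds on a dense set of feasible $\tau$, and throughout every phase, that is, every connected open set on which $B$ is analytic [K1]. If $r=2$ and $H_1=K_2$, then for every $\tau_1$ and almost every feasible $\tau_2$, every maximizer is multipodal.

**Theorem 3.** For every $\beta\in\mathbb R^r$, every graphon attaining the exponential random graph free energy
$$\Psi(\beta)=\max_W\,\big(S(W)+\beta\cdot t(W)\big)$$
is multipodal. The number of blocks is bounded for $\beta$ in any compact box. Such a box is a finite union of real-analytic cells on each of which $\Psi$ is analytic.

**Theorem 4.** Let $H$ have at least one edge and let $p,\tau\in(0,1)$. Every minimizer of the relative entropy with respect to $G(n,p)$ subject to $t(H,W)\ge\tau$ is multipodal. The same holds subject to $t(H,W)\le\tau$.

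These follow from one criterion. For a probability density $\rho$ on $[0,1]$, let $S(U,\rho)$ and $t(U,\rho)$ be computed with vertex measure $\rho(x)\,dx$. The pair $(U,\rho)$ is equivalent to an ordinary graphon [Lo]. Call $W$ *calm* if, for some $C$,
$$S(U,\rho)\le S(W)+C\,|t(U,\rho)-t(W)| \tag{2}$$
whenever $\|U-W\|_\infty$ and $\|\rho-1\|_\infty$ are sufficiently small.

**Theorem 5.** Every calm graphon is multipodal.

Some hypothesis is needed in Theorem 2. Perkins and van der Poel [PP] found entropy maximizers among claw-free graphons with infinitely many blocks. These also maximize entropy given the densities of all graphs on at most four vertices. For general constraints we do not classify the maximizers that are not calm.

### Method

Our argument has a parallel in the solution of the claw-free problem in [PP]. There a pair is red, green or blue according as $0<W<1$, $W=0$ or $W=1$. Concavity optimizes the values on red pairs. What remains is an inequality saying that red pairs weigh no more than blue pairs, and the blocks come from its equality case.

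That inequality holds for every vertex weighting and is tight at an optimizer, so it says that a certain kernel is negative semidefinite. We show that every calm graphon satisfies an inequality of this kind (Lemma 6), and use complex analysis to show that it forces a block structure. The exceptional edge–triangle maximizers are treated with the three-colouring directly.

The analytic part borrows the "lurking isometry" argument of interpolation theory [AM] and Ax's method of closed differential forms [Ax]. Analyticity of the equation for a row of $W$ was used for stars in [K1].

### Standard tools

We use the basic theory of complex analytic sets [GR] and the following facts. Let $\mathbb H$ be the upper half-plane and $d_{\rm hyp}$ the hyperbolic distance of curvature $-1$ on $\mathbb C\setminus\{0,1\}$.

**(A)** *Lyapunov–Schmidt reduction.* Suppose a holomorphic map of a Banach space has compact derivative at a fixed point. Then all nearby fixed points lie on a finite-dimensional complex submanifold $\{V(\xi):\xi\in\Omega\}$. Here $\Omega$ is a polydisc and $\xi$ is a continuous affine function of $V(\xi)$.

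**(B)** The holomorphic maps from a complex space to $\mathbb C\setminus\{0,1\}$ are equicontinuous for $d_{\rm hyp}$. Indeed, they do not increase the Kobayashi pseudodistance, which is continuous [Ba].

**(C)** *Fatou, Plessner, Privalov, Riesz* [Po]. A holomorphic function on $\mathbb H$ has a finite angular limit at almost every real point near which it is bounded in a Stolz angle. If it has angular limit $0$ on a set of positive measure, it vanishes identically. A holomorphic function on a rectifiable Jordan domain, continuous on the closure and zero on a boundary set of positive length, vanishes identically.

## 2. Two consequences of calmness

Write $W_x=W(x,\cdot)$ and $\sigma(v)=e^v/(1+e^v)$. For distinct vertices $u,v$ of a graph $H$ and complex $a,b\in L^2[0,1]$, consider
$$\int\prod_{i\in N(u)\setminus v}a(x_i)\prod_{i\in N(v)\setminus u}b(x_i)\prod_{ij\in E(H-u-v)}W(x_i,x_j)\,dx .$$
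Let $h_H(a,b)$ be its sum over ordered adjacent pairs $(u,v)$, and $g_H(a,b)$ its sum over ordered nonadjacent pairs. Put
$$P_H(a)=\sum_{v}\int\prod_{i\in N(v)}a(x_i)\prod_{ij\in E(H-v)}W(x_i,x_j)\,dx.$$
Direct differentiation gives
$$dt(H,W)[U]=\tfrac12\iint U(x,y)\,h_H(W_x,W_y),\qquad dP_H(a)[b]=\int h_H(a,W_y)\,b(y)\,dy. \tag{3}$$
We write $h_i,g_i,P_i$ when $H=H_i$.

Let $m=\max_i|V(H_i)|$ and
$$p(a)=(1,a,a^{\otimes2},\dots,a^{\otimes m})\in\bigoplus_{j\le m}L^2([0,1]^j).$$
By Cauchy–Schwarz, each of $h_i(a,\bar b)$ and $g_i(a,\bar b)$ has the form $\langle Jp(a),p(b)\rangle$ with $J$ bounded and self-adjoint.

**Lemma 6.** Let $W$ be calm. There is a real linear combination $h=\sum\beta_ih_i$ such that
$$W(x,y)=\sigma(h(W_x,W_y))\quad\text{a.e.} \tag{4}$$
There is also $C'>0$ such that
$$\iint\log\big(1+e^{h(W_x,W_y)}\big)\varphi(x)\varphi(y)\le C'\Big\|\int p(W_x)\varphi(x)\,dx\Big\|^2 \tag{5}$$
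for all bounded real $\varphi$ orthogonal to $1$ and to the functions $x\mapsto P_i(W_x)$.

*Proof.* Suppose $W\in\{0,1\}$ on a set of positive measure. Then $(1-\varepsilon)W+\varepsilon/2$ gains entropy of order $\varepsilon\log(1/\varepsilon)$ and changes $t$ by $O(\varepsilon)$, contradicting (2). So $0<W<1$ a.e.

Consider the vector space of bounded symmetric $U$ supported in some set $\{\delta\le W\le1-\delta\}$ with $\delta>0$. By (2) applied to $W\pm\varepsilon U$, the functional $\iint s'(W)U$ vanishes on the kernel of $dt$. It is therefore a linear combination of the components of $dt$, which gives (4). In particular, $W$ is bounded away from $0$ and $1$.

Now take $\rho=1+\varepsilon\varphi$ and $U(x,y)=W(x,y)(1-\varepsilon^2\varphi(x)\varphi(y))$. The change in $W$ cancels the second-order contribution of adjacent pairs, so
$$t(H_i,U,\rho)-t(H_i,W)=\frac{\varepsilon^2}2\iint g_i(W_x,W_y)\varphi(x)\varphi(y)+O(\varepsilon^3).$$
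Since $s(w)-ws'(w)=-\log(1-w)$,
$$S(U,\rho)-S(W)=\varepsilon\iint s(W)\varphi(x)-\frac{\varepsilon^2}2\iint\log(1-W)\varphi(x)\varphi(y)+O(\varepsilon^3).$$
Average (2) over $\pm\varepsilon$, divide by $\varepsilon^2$, and let $\varepsilon\to0$. This gives (5). ∎

In Sections 3 and 5, $W$ is calm, $h$ is as in Lemma 6, and $P=\sum\beta_iP_i$.

## 3. A complex curve of rows

Let $\mu$ be the law of $W_x$ in $L^2$, and let $X$ be its support. The map $a\mapsto(y\mapsto h(a,W_y))$ is a Hilbert–Schmidt operator applied to $p(a)$, so (4) shows that $X$ is compact. We must prove that $X$ is finite.

Regard a bounded Borel function $a$ on $X$ as the element $x\mapsto a(W_x)$ of $L^2$. By (4) and continuity, each $x\in X$ then corresponds to the function $\sigma(h(x,\cdot))$ on $X$. Put
$$u(a)(y)=h(a,y)\qquad(y\in X).$$
By Arzelà–Ascoli, $u$ is a compact polynomial map into the complex Banach space $C(X)$. That is, it maps bounded sets to precompact sets, and so its derivatives are compact operators.

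For $\ell\in C(X)$ put $a_\ell=1-e^{-\ell}$. For $x\in X$ put $\ell_x=\log(1+e^{h(x,\cdot)})$, so that $a_{\ell_x}=x$. The map $x\mapsto\ell_x$ is continuous and injective.

**Lemma 7.** There is a closed, conjugation-invariant set $Y\subset C(X)$, containing every $\ell_x$, such that
$$e^\ell=1+e^{u(a_\ell)}\quad\text{and}\quad 1+e^{h(a_\ell,a_{\ell'})}\ne0\qquad(\ell,\ell'\in Y). \tag{6}$$
Locally, $Y$ is an analytic subset of a finite-dimensional complex submanifold.

*Proof.* **A positive kernel.** By (5), the continuous kernel
$$K(x,y)=\ell_x(y)-C'\langle p(x),p(y)\rangle$$
has finitely many positive eigenvalues $\lambda_i$ on $L^2(\mu)$. Let $\psi_i$ be corresponding real orthonormal eigenfunctions. Then $\sum\lambda_i\psi_i(x)\psi_i(y)-K(x,y)$ is positive semidefinite. By continuity, it is positive semidefinite on every finite subset of $X$.

The number $\psi_i(x)$ is the value at $\ell_x$ of the entire function
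$$\ell\mapsto\lambda_i^{-1}\int\big(\ell(y)-C'\langle p(a_\ell),p(y)\rangle\big)\psi_i(y)\,d\mu(y).$$
Hence there is an entire map $q$ from $C(X)$ to a Hilbert space such that $\langle q(\ell_x),q(\ell_y)\rangle-\ell_x(y)$ is positive semidefinite. By Schur's product theorem, so is its exponential.

Put $E(\ell)=\bigoplus_{n\ge0}q(\ell)^{\otimes n}/\sqrt{n!}$, so that $\langle E(\ell),E(\ell')\rangle=e^{\langle q(\ell),q(\ell')\rangle}$. We obtain vectors $\phi_x$ in a Hilbert space with
$$\langle\phi_x,\phi_y\rangle\,\big(1+e^{h(x,y)}\big)=\langle E(\ell_x),E(\ell_y)\rangle. \tag{7}$$

**An isometry.** Write $h(a,\bar b)=\langle Jp(a),p(b)\rangle$, rescaling $p$ so that $\|J\|\le1$. Expand $e^h$ in tensor powers, and split the resulting self-adjoint contraction into its positive and negative parts. This gives entire Hilbert-valued maps $F_\pm$ with
$$1+e^{h(a_\ell,\overline{a_{\ell'}})}=\langle F_+(\ell),F_+(\ell')\rangle-\langle F_-(\ell),F_-(\ell')\rangle .$$
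By (7), the families $\phi_x\otimes F_+(\ell_x)$ and $(\phi_x\otimes F_-(\ell_x),E(\ell_x))$ have the same Gram matrix. After adding a third summand to the target, there is therefore an everywhere defined linear isometry $\mathcal V$ such that
$$T_\ell\phi:=\mathcal V(\phi\otimes F_+(\ell))-(\phi\otimes F_-(\ell),0,0)=(0,E(\ell),0) \tag{8}$$
holds for $(\ell,\phi)=(\ell_x,\phi_x)$.

Let $Y_0$ be the set of $\ell\in C(X)$ for which (8) has a solution $\phi$. If $(\ell,\phi)$ and $(\ell',\phi')$ are solutions, then, since $\mathcal V$ is an isometry,
$$\langle\phi,\phi'\rangle\big(1+e^{h(a_\ell,\overline{a_{\ell'}})}\big)=e^{\langle q(\ell),q(\ell')\rangle}\neq0. \tag{9}$$

**Analyticity.** For every $\ell$, the number $h(a_\ell,\overline{a_\ell})$ is real, so $\|F_+(\ell)\|>\|F_-(\ell)\|$. Thus $T_\ell$ is bounded below for *every* $\ell\in C(X)$. If $L$ is a bounded left inverse of $T_{\ell_0}$, then near $\ell_0$ the only possible solution of (8) is
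$$\phi=(LT_\ell)^{-1}L(0,E(\ell),0).$$
So near each point of $C(X)$, the set $Y_0$ is defined by holomorphic equations. In particular, it is closed.

Let $Y$ consist of the $\ell$ with $\ell,\bar\ell\in Y_0$ and $e^\ell=1+e^{u(a_\ell)}$. Then (6) follows from (9). Near $\ell_0\in Y$ the last equation reads
$$\ell=\ell_0+\operatorname{Log}\big(e^{-\ell_0}(1+e^{u(a_\ell)})\big).$$
The right side has compact derivative, so (A) applies. ∎

**Lemma 8.** If $X$ is infinite, there is a holomorphic map $a:\mathbb H\to C(X)$ such that:

1. $a(z)=\sigma(u(a(z)))$, with values in $\mathbb C\setminus\{0,1\}$;
2. the functions $a(z)$, $z\in\mathbb H$, are equicontinuous on $X$ for $d_{\rm hyp}$;
3. $a(z)$ takes values in $(0,1)$ for $z$ on some smooth arc;
4. for no $\zeta\in\mathbb R$ does $a(\zeta+i\eta)$ converge in $C(X)$ as $\eta\downarrow0$.

*Proof.* The real points of $Y$ have an accumulation point. Consider pairs $(Z,x)$, where $Z$ is a closed conjugation-invariant analytic subset of $Y$ whose real points accumulate at $x$. Choose one with $\dim_xZ$ minimal.

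The singular locus of $Z$ has smaller dimension at $x$, so its real points do not accumulate there. Hence $Z$ has a real regular point $x'$ of some dimension $n\ge1$.

Suitable point evaluations $\ell(y_1),\dots,\ell(y_n)$ are local coordinates on $Z$ at $x'$, and they commute with conjugation. Fix $n-1$ of them at their values at $x'$. The resulting closed analytic set is, near $x'$, a smooth curve containing an arc of real points. Let $\Gamma$ be its irreducible component through $x'$. The normalization $\Sigma\to\Gamma$ is a proper map with finite fibres from a connected Riemann surface.

By (6), $a_\ell=\sigma(u(a_\ell))$ omits $0$ and $1$. Some evaluation of $a_\ell$ is nonconstant on $\Sigma$, so the universal cover of $\Sigma$ is $\mathbb H$. This gives $\ell:\mathbb H\to\Gamma$, and we set $a(z)=a_{\ell(z)}$. Properties 1 and 3 follow.

For each $z$, the map $\ell'\mapsto\sigma(h(a(z),a_{\ell'}))$ is holomorphic from $Y$ to $\mathbb C\setminus\{0,1\}$, by (6). Its value at $\ell_y$ is $a(z)(y)$. So (B) gives property 2.

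Suppose $a$ converges along a vertical ray. Then both $e^{-\ell}=1-a$ and $e^{\ell}=1+e^{u(a)}$ converge uniformly. Hence the continuous path $\ell$ converges, with limit in the closed set $\Gamma$. Since $\Sigma\to\Gamma$ is proper with finite fibres, the path converges in $\Sigma$. By the covering property the ray then converges in $\mathbb H$, which is false. ∎

## 4. An algebraicity lemma

**Lemma 9.** Let $\Omega$ be a polydisc with coordinates $\xi$, and let $\mathcal R=\mathcal O(\Omega)[\alpha_1,\dots,\alpha_k]$. Let $\Phi\in\mathcal R$ and $c_1,\dots,c_k>0$. Put
$$u_j=c_j^{-1}\frac{\partial\Phi}{\partial\alpha_j},\qquad \omega_j=du_j-\frac{d\alpha_j}{\alpha_j(1-\alpha_j)}.$$
Let $\gamma=(\xi,\alpha)$ be a holomorphic map from a plane domain to $\Omega\times(\mathbb C\setminus\{0,1\})^k$ such that $(\partial_\xi\Phi)\circ\gamma=0$ and $\gamma^*\omega_j=0$ for all $j$. Let $A$ be the span of the vectors $\alpha'(z)$. Suppose that for some $z$ the bilinear form
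$$(v,v')\mapsto\sum_j\frac{c_jv_jv_j'}{\alpha_j(z)(1-\alpha_j(z))} \tag{10}$$
is nondegenerate on $A$.

Then each $\alpha_j(z)$ is algebraic over the fraction field $\mathcal K$ of the ring $\{f(\xi(z)):f\in\mathcal O(\Omega)\}$.

*Proof.* **Step 1: a manifold in which $\gamma$ is generic.** Let $I=\{f\in\mathcal R:f\circ\gamma=0\}$. Choose $z_0$ and $f_1,\dots,f_n\in I$ with independent differentials at $\gamma(z_0)$, with $n$ maximal over all such choices. Let $M$ be a small connected piece of $\{f_1=\dots=f_n=0\}$ around $\gamma(z_0)$, on which a fixed $n\times n$ Jacobian minor is nonzero.

For each coordinate not used in this minor, let $D_if$ be the Jacobian determinant of $(f_1,\dots,f_n,f)$ with respect to the chosen coordinates and that one. The vector fields $D_i$ preserve $\mathcal R$ and form a frame for $TM$. Maximality of $n$ gives $D_iI\subset I$. So every $f\in I$ vanishes to infinite order on $M$ at $\gamma(z_0)$. Therefore
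$$f\in\mathcal R\text{ vanishes on }M\iff f\text{ vanishes along }\gamma. \tag{11}$$

By (11), we may move $z_0$ slightly and shrink $M$ so that $d\xi$ and $(\omega_j)_j$ have constant rank on $TM$, and (10) is nondegenerate at $z_0$.

**Step 2: constant relations.** Let $(\omega_i)_{i\in J}$ be a basis for the span of the $\omega_j$ on $M$, and write $\omega_j=\sum_{i\in J}\lambda_{ji}\omega_i$. The forms are closed, so locally $\omega_j=dF_j$. Each $F_j$ is a function of $(F_i)_{i\in J}$, and hence so is each $\lambda_{ji}$.

The $F_i$ are constant along $\gamma$, so the $\lambda_{ji}$ are too. By Cramer's rule, $\lambda_{ji}$ is a ratio of elements of $\mathcal R$. Thus (11) makes it constant on $M$.

Again by (11), $d\Phi=\sum c_ju_j\,d\alpha_j$ on $M$. Taking the exterior derivative gives
$$0=\sum_jc_j\,\omega_j\wedge d\alpha_j=\sum_{i\in J}\omega_i\wedge\sum_jc_j\lambda_{ji}\,d\alpha_j .$$
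Contract with $\gamma'(z)$ and use the independence of the $\omega_i$. This gives $\sum_jc_j\lambda_{ji}\alpha_j'(z)=0$ near $z_0$, and hence for all $z$. Consequently
$$\sum_jc_jv_j\omega_j=0\quad\text{on }M,\text{ for every }v\in A. \tag{12}$$

**Step 3: the fibres are discrete.** Suppose $0\ne\delta\in T_{\gamma(z_0)}M$ and $d\xi(\delta)=0$. The fibre of $\xi|_M$ through $\gamma(z_0)$ is a manifold, and it is an open subset of an algebraic set in $\mathbb C^k$. Cutting it by affine hyperplanes gives a smooth germ of an algebraic curve tangent to $\delta$.

On the smooth projective model of this curve, (12) says
$$d\Big(\sum_jc_jv_ju_j\Big)=\sum_jc_jv_j\,d\log\frac{\alpha_j}{1-\alpha_j}.$$
The right side has at most simple poles. The differential of a nonconstant meromorphic function has a pole of order at least two. So both sides vanish.

Thus $d\alpha(\delta)$ is orthogonal to $A$ for the form (10). It also lies in $A$, because the affine equations of $\alpha(z_0)+A$ belong to $I$. Hence $d\alpha(\delta)=0$, so $\delta=0$, a contradiction.

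It follows that $(\partial f_i/\partial\alpha_j)$ has rank $k$ at $\gamma(z_0)$. So $\mathcal K(\alpha)$ has no nonzero $\mathcal K$-derivation, and is therefore algebraic over $\mathcal K$. ∎

## 5. Proof of Theorem 5

Suppose $X$ is infinite, and take $a$ from Lemma 8. We find a vertical limit of $a$, contradicting property 4.

**Step 1: a bounded function.** For $w,w'\in\mathbb C\setminus\{0,1\}$ with $d_{\rm hyp}(w,w')\le\frac12$, put
$$\theta(w,w')=\frac{(w-w')^3}{w(1-w)w'(1-w')}.$$
We claim that $\theta\to0$ as $w\to0$, $1$ or $\infty$, so that $\theta$ is bounded.

Near $0$ the hyperbolic density is $(1+o(1))/(|w|\log(1/|w|))$. Since $e^{1/2}<1.7$, for small $w$ we have
$$\min(|w|,|w'|)\ge\max(|w|,|w'|)^{1.7}.$$
Hence $\theta=O(\max(|w|,|w'|)^{0.3})$. The other two cases follow because the isometries $w\mapsto1-w$ and $w\mapsto1/w$ preserve $|\theta|$.

**Step 2: limits outside finitely many classes.** By property 2, cover $X$ by finitely many nonempty open sets $O_i$, on each of which the image of every $a(z)$ has hyperbolic diameter at most $\frac12$.

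Write $y\sim y'$ if $a(z)(y)=a(z)(y')$ for all $z$. Let $X_1,\dots,X_k$ be the equivalence classes that contain some $O_i$. They are closed, and $c_j:=\mu(X_j)>0$. Let $\alpha_j(z)$ be the value of $a(z)$ on $X_j$. Put
$$X_\infty=X\setminus\bigcup_jX_j,\qquad v(z)=u(a(z))|_{X_\infty}\in C_b(X_\infty).$$
We allow $k=0$ or $X_\infty=\emptyset$.

The set $X_\infty$ is covered by those $O_i$ that contain two points $y\not\sim y'$. For such a pair, $\theta(a(z)(y),a(z)(y'))$ is bounded, holomorphic and not identically zero. By (C) it has a nonzero angular limit almost everywhere.

By Step 1, for almost every $\zeta\in\mathbb R$, the values of $a(z)$ on $X_\infty$ therefore stay in a compact subset of $\mathbb C\setminus\{0,1\}$ as $z\to\zeta$ in any Stolz angle. Apply (C) to the functions $a(z)(y)$, for $y$ in a countable dense subset of $X_\infty$, and use equicontinuity. We find that $\sigma(v(z))=a(z)|_{X_\infty}$ has an angular limit in the supremum norm at almost every $\zeta$.

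This limit is bounded away from $0$ and $1$. Since $\sigma$ is a covering map onto $\mathbb C\setminus\{0,1\}$, the function $v(z)$ also has an angular limit $v(\zeta)$ in norm.

**Step 3: a finite-dimensional chart.** Write $(b,\alpha)$ for the function equal to $b$ on $X_\infty$ and to $\alpha_j$ on $X_j$. Then
$$u(b,\alpha)|_{X_\infty}=\sum_\nu\alpha^\nu R_\nu(b),$$
where the sum is finite and the $R_\nu$ are compact polynomial maps on $C_b(X_\infty)$.

Choose a largest subfamily $R_1,\dots,R_n$ that is linearly independent at $\sigma(v(z))$ for some $z$. Choose continuous linear functionals $L_1,\dots,L_n$ such that
$$\Delta(v)=\det\big(L_iR_j(\sigma(v))\big)$$
is not identically zero along $v(z)$.

Where $\Delta(v)\ne0$, let $K(v)$ be the linear combination of the $R_j(\sigma(v))$ satisfying $L_iK(v)=L_iv$ for all $i$. The map $K$ is holomorphic with compact derivative. By maximality of $n$, we have $K(v(z))=v(z)$ whenever $\Delta(v(z))\neq0$.

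By (C), $\Delta(v(\zeta))\ne0$ almost everywhere. The boundary values lie in a separable space. So we can choose a boundary value $v^*$, with $\Delta(v^*)\ne0$, such that each neighbourhood of $v^*$ contains $v(\zeta)$ for a set of $\zeta$ of positive measure. Then $K(v^*)=v^*$. Apply (A) at $v^*$ to obtain a small chart $V(\xi)$, $\xi\in\Omega$.

By Egorov's theorem, there is a compact set $E\subset\mathbb R$ of positive measure on which $v(\zeta)$ is as close to $v^*$ as we wish, and on which convergence in the cones $|\operatorname{Re}z-\zeta|\le\operatorname{Im}z$ is uniform. Take $\delta$ small, shrink $E$ to have diameter less than $\delta$, and put
$$\Lambda=\{x+i\eta:\ \min E<x<\max E,\ \operatorname{dist}(x,E)<\eta<\delta\}.$$
This is a rectifiable Jordan domain with $E\subset\partial\Lambda$. The map $v$ extends continuously to $\overline\Lambda$ and stays close to $v^*$ there. Hence $v(z)=V(\xi(z))$, where $\xi:\overline\Lambda\to\Omega$ is continuous, and holomorphic in $\Lambda$.

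**Step 4: limits of the $\alpha_j$.** Define
$$\Phi(\xi,\alpha)=P\big(\sigma(V(\xi)),\alpha\big)+\int_{X_\infty}\Big[\operatorname{Log}\frac{1+e^{V(\xi)}}{1+e^{v^*}}-V(\xi)\,\sigma(V(\xi))\Big]d\mu .$$
This is holomorphic in $\xi$ and polynomial in $\alpha$. By (3), with $u=u(\sigma(V),\alpha)$,
$$\partial_\xi\Phi=\int_{X_\infty}(u-V)\,\partial_\xi\sigma(V)\,d\mu,\qquad \partial_{\alpha_j}\Phi=\int_{X_j}u\,d\mu .$$
By property 1, the curve $\gamma=(\xi(z),\alpha(z))$ on $\Lambda$ satisfies the differential hypotheses of Lemma 9.

By the identity theorem, the span $A$ of the $\alpha'(z)$ is the same whether $z$ ranges over $\Lambda$, over $\mathbb H$, or over the arc in property 3. So $A$ has a basis of real vectors. On that arc, the Gram determinant of (10) in this basis is positive. The determinant is holomorphic on $\mathbb H$, so it is not identically zero on $\Lambda$.

Lemma 9 now shows that each $\alpha_j$ satisfies a nontrivial polynomial equation whose coefficients are holomorphic in $\Lambda$ and continuous on $\overline\Lambda$. By (C), the leading coefficient is nonzero at almost every $\zeta\in E$. At such a point, $\alpha_j(\zeta+i\eta)$ is bounded as $\eta\downarrow0$, and its cluster set is finite and connected. So it converges.

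Together with Step 2, this shows that $a(\zeta+i\eta)$ converges uniformly on $X$ for almost every $\zeta\in E$. This contradicts Lemma 8. Hence $X$ is finite and $W$ is multipodal. ∎

## 6. Proofs of Theorems 2–4

We use the standard facts that graphon space is compact in the cut metric, that $t$ is continuous, and that $S$ is upper semicontinuous [Lo, CV].

Let $\mathcal C\subset\mathbb R^r$ be convex, and let $W$ maximize $S+\beta\cdot t$ subject to $t\in\mathcal C$. Call $W$ *singular* if there is $c\neq0$ such that

- $c\cdot(\tau'-t(W))\ge0$ for all $\tau'\in\mathcal C$, and
- $\sum c_ih_i(W_x,W_y)$ is nonnegative a.e. on $\{W>0\}$ and nonpositive a.e. on $\{W<1\}$.

The next lemma is the usual constraint qualification argument [Ro].

**Lemma 10.** A maximizer that is not singular is calm, and hence multipodal.

*Proof.* Let $\tau=t(W)$. The vectors $dt[W'-W]-(\tau'-\tau)$, with $W'$ a graphon and $\tau'\in\mathcal C$, form a convex set containing $0$. A supporting hyperplane at $0$ would make $W$ singular. So $0$ is an interior point.

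Choose pairs $(W_j,\tau_j)$ whose vectors $v_j$ are small positive and negative multiples of the coordinate vectors. There are Lipschitz functions $\lambda_j\ge0$ on $\mathbb R^r$ with $\lambda_j(0)=0$ and $\sum\lambda_j(y)v_j=y$. Put
$$U_y=U+\sum_j\lambda_j(y)(W_j-U),\qquad \Xi(y)=t(U_y,\rho)-\tau-\sum_j\lambda_j(y)(\tau_j-\tau).$$

For $(U,\rho)$ near $(W,1)$, the map $y\mapsto y-\Xi(y)$ is $\frac12$-Lipschitz on a fixed small ball. So $\Xi$ has a zero with $|y|\le2\delta$, where $\delta=|t(U,\rho)-\tau|$.

Then $t(U_y,\rho)$ lies in $\mathcal C$ and is within $O(\delta)$ of $\tau$, so $S(U_y,\rho)\le S(W)+O(\delta)$. Concavity gives $S(U_y,\rho)\ge S(U,\rho)-O(\delta)$. This proves (2). ∎

**Proof of Theorem 2.** Condition (1) gives calmness, because $S(U,\rho)\le B(t(U,\rho))$. For feasible $\tau_0$ and large $C$, a maximizer of $B(\tau)-C|\tau-\tau_0|$ satisfies (1) and lies within $O(1/C)$ of $\tau_0$. This proves density.

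Let $r=2$ and $H_1=K_2$. We may assume the edge density $e$ lies in $(0,1)$. Mixing with the constant graphon $e$ does not decrease entropy. Hence
$$B(e,\cdot)\text{ is nondecreasing up to }t(H_2,e)\text{ and nonincreasing after it.} \tag{13}$$
So $B(e,\cdot)$ is differentiable at almost every $\tau_2$.

At such a point, let $\delta=|t(U,\rho)-(e,\tau_2)|$. Mixing $U$ with $0$ or $1$, with weight $O(\delta)$, restores the edge density. Thus
$$S(U,\rho)\le B(e,\tau_2+O(\delta))+O(\delta)\le B(e,\tau_2)+O(\delta).$$
So every maximizer is calm. ∎

**Proof of Theorem 3.** Maximizers satisfy (2) with $C=|\beta|$, so they are multipodal. By differentiation, they satisfy (4) with the given $\beta$.

Suppose $\beta_n\to\beta$, and maximizers $W_n$ for $\beta_n$ have numbers of distinct rows tending to infinity. After passing to a subsequence and relabelling, $W_n\to W$ in cut norm. Since $\Psi$ is continuous, $W$ is a maximizer for $\beta$ and $S(W_n)\to S(W)$. Strong concavity of $s$ and upper semicontinuity, applied to $(W_n+W)/2$, give $W_n\to W$ in $L^2$.

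Define $K(a)(y)=\sigma(h(a,W_y))$, and define $K_n$ in the same way from $(W_n,\beta_n)$. On a fixed complex $L^2$-neighbourhood of the $[0,1]$-valued functions, these maps are holomorphic and $K_n\to K$ uniformly. The range of $K$ lies in the finite-dimensional space $\mathcal E$ of functions constant on the blocks of $W$.

The fixed points of $K$ are isolated. Otherwise there is a nonconstant holomorphic curve on which $a_j=\sigma(u_j)$, with each $u_j$ a polynomial in $a$. Let $d\ge1$ be the dimension of the $\mathbb Q$-span of the $u_j$ modulo constants. The field generated by all $u_j$ and $e^{u_j}$ is algebraic over the field generated by $d$ of the exponentials. This contradicts Ax's theorem [Ax] that its transcendence degree over $\mathbb C$ is at least $d+1$.

Thus $K$ has finitely many $[0,1]$-valued fixed points. The rows of $W_n$ are fixed points of $K_n$, so they approach this finite set. Near each of its points, the contraction principle solves $a=K_n(a)$ for the component of $a$ in $\mathcal E^\perp$. The remaining holomorphic equation in $\mathcal E$ converges uniformly to $a=K(a)$. By Rouché's theorem in several variables, its number of solutions is bounded by the multiplicity of that fixed point. This contradicts the choice of $W_n$.

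On a compact box, $\Psi$ is therefore a maximum over graphons with boundedly many blocks. So it is definable in the real exponential field. Definable functions there are analytic on each cell of a finite analytic cell decomposition [DM]. ∎

**Proof of Theorem 4.** Up to a constant, the negative relative entropy is $S+\beta\,t(K_2,\cdot)$ for some $\beta$. Apply Lemma 10 with the graphs $K_2,H$. For a singular optimizer, $c=(0,c_2)$.

For the upper tail, replacing $W$ by $\max(W,p)$ shows that $W\ge p$. So $h_H(W_x,W_y)>0$. Singularity has $c_2>0$, and so forces $W=1$.

For the lower tail, singularity has $c_2<0$. It forces both $t(H,W)=\tau>0$ and $\iint W\,h_H(W_x,W_y)=0$. This is impossible, since the integral equals $2|E(H)|\,t(H,W)$. ∎

## 7. Proof of Theorem 1

Let $W$ be a maximizer with edge density $e$ and triangle density $\tau$. If $\tau=e^3$, then $W$ is constant by strict concavity. So assume $\tau\ne e^3$, and hence $0<e<1$.

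As in [PP], call a pair *green* if $W=0$, *blue* if $W=1$, and *red* otherwise. Statements about vertices, pairs and triples are meant almost everywhere.

Call $W$ a *join* of its restrictions to the parts of a partition if all pairs between different parts are blue. The entropy and the two densities of a join depend only on the sizes, entropies and two densities of its factors. So each factor of a maximizer is itself a maximizer.

### 7.1 Boundary points

If $\tau=e^{3/2}$, equality holds in $\sum\lambda_i^3\le(\sum\lambda_i^2)^{3/2}\le e^{3/2}$, where the $\lambda_i$ are the eigenvalues of $W$. Then $W$ is $0/1$-valued and has rank one, so it is multipodal.

If $\tau=0$, the support of $W$ has measure $m\le\frac12$ by Mantel's theorem. Jensen's inequality gives $S(W)\le\frac m2s(e/m)\le\frac14s(2e)$. Equality holds only for the balanced bipartite graphon with value $2e$.

Pikhurko and Razborov [PR] proved that a graphon of minimum triangle density at given edge density $e<1$ is a join of a triangle-free graphon and finitely many zero graphons. By the previous paragraph, such a maximizer is multipodal.

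So all boundary maximizers are multipodal. At every other feasible point, mixing an extremal graphon with the constant $e$ shows that the maximum entropy is positive. Consequently,
$$\text{maximizers that are triangle-free or have no red pairs are multipodal.} \tag{14}$$

### 7.2 Singular maximizers

We may now assume that red pairs have positive measure. We speak of the *lower case* if $\tau<e^3$ and the *upper case* if $\tau>e^3$. By (13), $W$ remains a maximizer when the triangle constraint is relaxed to "at most $\tau$" in the lower case, or "at least $\tau$" in the upper case. By Lemma 10, we may assume $W$ is singular for the relaxed problem.

Put $G(x,y)=\langle W_x,W_y\rangle$ and $d(x)=\int W_x$. Since red pairs exist, the triangle coefficient of $c$ is nonzero. In the lower case, singularity therefore gives $\kappa$ with
$$G\le\kappa\text{ on }\{W>0\},\qquad G\ge\kappa\text{ on }\{W<1\}. \tag{15}$$
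In the upper case both inequalities are reversed. In either case $G=\kappa$ on red pairs.

If all pairs were red, $G$ would be constant. Then all rows would be equal and $W$ would be constant. So non-red pairs have positive measure.

Call a bounded symmetric $U$ *admissible* if it is supported in some $R_\delta=\{\delta\le W\le1-\delta\}$.

**Lemma 11.** Let $U$ be admissible and $\varphi$ bounded, with $\int\varphi=0$ and $\iint U+2\int\varphi d=0$. Then
$$\begin{aligned}Q(U,\varphi)={}&\iiint U(x,y)U(x,z)W(y,z)+\iint U(x,y)\,\langle W_xW_y,\varphi\rangle\\&+\iint W(G-\kappa)\,\varphi(x)\varphi(y)\end{aligned}$$
is nonnegative in the lower case and nonpositive in the upper case.

*Proof.* Fix an admissible $U_0$ with integral $1$. For a suitable $\eta=O(\varepsilon^2)$, the weighted graphon $(W+\varepsilon U+\eta U_0,\,1+\varepsilon\varphi)$ has edge density $e$. Expand $t(K_3,\cdot)-3\kappa\,t(K_2,\cdot)$, using $G=\kappa$ on red pairs. The triangle density is $\tau+q_1\varepsilon+3Q\varepsilon^2+O(\varepsilon^3)$, and the entropy is $S(W)+q_2\varepsilon+O(\varepsilon^2)$, for some $q_1,q_2$.

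Suppose $Q$ has the wrong sign. We can then move the triangle density into the relaxed constraint by an arbitrarily small amount $\vartheta>0$, losing only $O(\vartheta)$ entropy. If $q_1\ne0$, choose the sign of $\varepsilon$ to move it in that direction. If $q_1=0$, choose the sign so that $q_2\varepsilon\ge0$.

Now mix with the constant $e$, with weight $\vartheta/3$. The relaxed constraint still holds, and the non-red pairs gain entropy of order $\vartheta\log(1/\vartheta)$. This contradicts maximality. ∎

Let $f$ be bounded and supported in $R_\delta$, not necessarily symmetric. Give each vertex an independent uniform sign $\epsilon$, which yields an equivalent graphon. Apply Lemma 11 with $\varphi=0$ and $U((x,\epsilon),(y,\epsilon'))=\epsilon f(x,y)+\epsilon'f(y,x)$. We get
$$\iiint f(x,y)f(x,z)W(y,z)\ \begin{cases}\ge0&\text{in the lower case,}\\ \le0&\text{in the upper case.}\end{cases} \tag{16}$$

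Let $V_+=\{x:\|W_x\|^2>\kappa\}$. Since $L^2$ is separable, $V_+$ splits into countably many *cells*, within each of which $G>\kappa$. We also note:
$$\text{if }xy\text{ is red and }W_y=0\text{ on the red neighbourhood of }x,\text{ then }x\in V_+. \tag{17}$$
Indeed, $\kappa=G(x,y)\le|\{W_x=1\}|<\|W_x\|^2$.

**The upper case is impossible.** Taking $f=1_{R_\delta}$ in (16) shows that all pairs inside a red neighbourhood are green. By (17), red neighbourhoods lie in $V_+$. So some red neighbourhood meets a cell in positive measure. But in the upper case all pairs inside a cell are blue, a contradiction.

### 7.3 The lower case

Now all pairs inside a cell $Z$ are green. Take $f(x,y)=1_{R_\delta}(x,y)(1-\lambda1_Z(y))$ in (16) and let $\lambda\to\infty$. This gives:
$$\text{if }xy\text{ and }xz\text{ are red and }y\in V_+,\text{ then }yz\text{ is green.} \tag{18}$$
This is the forbidden-triangle condition of [PP], with green and blue exchanged. By (17), a red pair has both ends in $V_+$ or neither.

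**Red pairs outside $V_+$.** For such a pair, $\|W_x-W_y\|^2\le\kappa+\kappa-2\kappa=0$. So the red neighbourhood of $x$ lies in $T=\{y:W_y=W_x\}$. This set has positive measure, and $W$ equals a constant $w\in(0,1)$ on $T\times T$.

If $z\notin T$ and $xz$ were green, then $G(x,z)\le|\{W_x=1\}|<\|W_x\|^2=\kappa$, contradicting (15). Hence $T$ is a constant join factor of $W$. Since $|T|(1-w^2)=1-\kappa>0$, there are only finitely many such factors.

**Red pairs inside $V_+$.** Suppose the set $R$ of these pairs has positive measure. We show that $R$ lies inside one triangle-free join factor.

For $U$ supported in $R$, the first term of $Q(U,\varphi)$ vanishes by (18), so $Q$ is affine in $U$. Given a mean-zero $\varphi$, choose such a $U$ satisfying the condition of Lemma 11. Then add arbitrary multiples of admissible functions on $R$ with integral zero. Since $Q\ge0$, the function $\langle W_xW_y,\varphi\rangle$ is constant on $R$.

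This also holds for $\varphi=1$. So $W_xW_y$ is the same function for all $xy\in R$. By (18) this function is $0/1$-valued. Thus there is a set $N$ with
$$W_xW_y=1_N\quad(xy\in R),\qquad |N|=\kappa. \tag{19}$$
Let $M$ be the complement of $N$. The ends of pairs in $R$ are blue to all of $N$, so they lie in $M$.

By (15), the kernel $D=W(\kappa-G)$ equals $(\kappa-G)_+$, a continuous function of the two rows. Take a mean-zero $\varphi$ supported in $M$, and a corresponding $U$ supported in $R$. Lemma 11 and (19) give
$$\iint D(x,y)\varphi(x)\varphi(y)\le0.$$
So $D$ is a nonnegative, conditionally negative semidefinite kernel on the support of the law of the rows of $M$.

For such a kernel, $D(x,y)=0$ implies $D(x,\cdot)=D(y,\cdot)$. Indeed, the difference of the point masses at $x$ and $y$ is then a null vector, and Cauchy–Schwarz applies.

Fix a typical pair $xy\in R$, so $D(x,y)=0$. For $z\in M$, (19) shows that one of $D(x,z)$ and $D(y,z)$ vanishes. Hence both do, and $D(z,\cdot)=D(x,\cdot)=0$ on $M$. Therefore
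$$G\ge\kappa\text{ on }M\times M,\qquad \|W_z\|^2\ge\kappa\text{ for }z\in M. \tag{20}$$

Let $z\in M\setminus V_+$. The constant factors $T$ lie in $N$, so $z$ has no red neighbours. Thus $W_z$ is the indicator of a set of measure $\kappa$. Since $G(z,x)\ge\kappa$ and $G(z,y)\ge\kappa$, equation (19) gives $W_z=1_N$. It follows that every non-green pair in $M$ has both ends in $V_+$, and has $G=\kappa$.

We claim that no pair in $M$ is blue. Otherwise, let $F$ be the symmetric set of blue pairs of $M$ between two distinct cells, chosen so that $|F|>0$. Take an admissible $U_0\ge0$ on $R$ with integral $|F|$, and put $U=U_0-1_F$.

For small $\varepsilon>0$, $W+\varepsilon U$ is a graphon of edge density $e$. Its entropy exceeds $S(W)$, because of the gain of order $\varepsilon\log(1/\varepsilon)$ on $F$. Two pairs of $F$ sharing a vertex have a green third side, and so do two pairs of $R$. In the expansion of the triangle density:

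- the linear term is zero, since $G=\kappa$ on the support of $U$;
- the quadratic term is nonpositive, since only products of one $F$-pair and one $R$-pair contribute;
- the cubic term is zero, since $U$ vanishes on green pairs.

This contradicts maximality and proves the claim.

So every non-green pair in $M$ belongs to $R$. A vertex of $M$ incident with $R$ is blue to $N$, by (19). Any other vertex of $M$ has its row supported in $N$, and is blue to $N$ by (20). Hence $M$ is a join factor. It is triangle-free by (19).

**Conclusion.** The graphon $W$ is a join of finitely many constant factors, at most one triangle-free factor, and at most one factor without red pairs. Each factor is a maximizer, so (14) shows that $W$ is multipodal. ∎
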